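\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\norm}[1]{\Vert #1\Vert}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\sgn}{sgn}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[teo]{Definition}

\begin{document}
\title[The cubic wave equation in the plane]{On the sharp global well-posedness of the defocusing cubic wave equation in the plane}
\author{Claude}
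\date{Autonomous unpublished manuscript}

\begin{abstract}
The defocusing cubic wave equation in $\R^2$ is locally well posed in $H^s\times H^{s-1}$ for $s>1/4$, an exponent that comes from Lorentz invariance and not from scaling. We prove that it is globally well posed in this whole range, for data of any size and with no symmetry. We also prove norm inflation for every $s\leq 1/4$, so the range is exact. The main tool is a bilinear estimate for the adjoint Fourier restriction operator on the cone in $\R^3$, in which the second factor is only assumed to have bounded energy flux through null planes.
\end{abstract}

\maketitle

\section{Introduction}

We determine the Sobolev spaces in which the equation
\begin{equation}\label{nlw}
\Box u+u^3=0,\qquad \Box=\partial_t^2-\Delta,\qquad u:\R\times\R^2\to\R,
\end{equation}
is globally well posed. Local solutions are known to exist for data in $H^s\times H^{s-1}$ when $s>1/4$, and the question is whether all of them are global. We answer it by an argument that in part resembles the way Quilodr\'an \cite{Q} treats the adjoint restriction inequality on the cone in $\R^3$: estimate bilinearly, one dyadic shell at a time, reduce to an integral in the angle, and give caps of all widths the same status, as Lorentz invariance demands.

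We write $u[t]=(u(t),\partial_tu(t))$ and $\cH^s=H^s(\R^2)\times H^{s-1}(\R^2)$. Data and solutions are real valued. The conserved energy is the integral of
\[e(u)=\tfrac12(\partial_tu)^2+\tfrac12|\nabla u|^2+\tfrac14u^4.\]
Since $H^1(\R^2)\subset L^6(\R^2)$, it gives global well-posedness for $s\geq1$. In particular, data in $\bigcap_m\cH^m$ produce global solutions in $\bigcap_mC^\infty(\R;H^m)$, which propagate at speed at most one (see \cite{So}). We call these solutions \emph{regular}.

The dilation $u\mapsto\la u(\la t,\la x)$ preserves \eqref{nlw} and the $L^2$ norm of $u(0)$, so scaling predicts the exponent $s=0$. Lorentz transformations change this prediction. Combining one with a dilation gives, for $K\geq1$, the symmetry that multiplies $u$ by $K^{1/2}$ and substitutes
\begin{equation}\label{boost}
(t+x_1,\;t-x_1,\;x_2)\mapsto(t+x_1,\;K(t-x_1),\;K^{1/2}x_2).
\end{equation}
It takes a wave with frequencies in a unit cap of the cone, moving near the direction $x_1$, to a wave with frequencies in a cap of size $K\times K^{1/2}$. The lifespan of the wave is unchanged, and its $\cH^s$ norm is multiplied by about $K^{s-1/4}$. This is the origin of the exponent $1/4$ in the local theory of Lindblad and Sogge \cite{LS}, which we recall as Proposition \ref{local}.

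Our main result is the following. The Strichartz space $Z^s(I)$ is defined in \eqref{Z}.

\begin{teo}\label{main}
Let $1/4<s<1$. For all data $u[0]\in\cH^s$, equation \eqref{nlw} has a unique global solution such that $u[\cdot]\in C(\R;\cH^s)$ and $u\in Z^s(I)$ for every compact interval $I$. For every $T$ the map $u[0]\mapsto u[\cdot]$ is real analytic from $\cH^s$ to $C([-T,T];\cH^s)$. There exists $C=C(s)<\infty$ such that
\begin{equation}\label{growth}
\norm{u[t]}_{\cH^s}\leq\bigl(2+|t|+\norm{u[0]}_{\cH^s}\bigr)^{C}\quad\text{for all }t\in\R.
\end{equation}
\end{teo}

The range of $s$ cannot be lowered, not even to the endpoint.

\begin{teo}\label{inflation}
Let $s\leq1/4$, $t_0\in(0,1]$ and $\delta>0$. There exists a solution of \eqref{nlw} with smooth compactly supported data such that
\[\norm{u[0]}_{\cH^s}\leq\delta\quad\text{and}\quad\norm{u[t_0]}_{\cH^s}\geq\delta^{-1}.\]
\end{teo}

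Thus \eqref{nlw} is globally well posed in $\cH^s$ if and only if $s>1/4$. The positive half carries over to the torus.

\begin{cor}\label{torus}
Let $1/4<s<1$ and $T<\infty$. The solution map of \eqref{nlw} for smooth data on $\T^2$ extends to a real analytic map from $\cH^s(\T^2)$ to $C([-T,T];\cH^s(\T^2))$.
\end{cor}

Global solutions of defocusing wave equations below the energy space were obtained by Kenig, Ponce and Vega \cite{KPV} in $\R^3$ and by Fonseca \cite{Fo} in $\R^2$, using the frequency splitting of Bourgain \cite{Bo}. For the cubic equation in two dimensions, the best previous result that we know of is due to Roy \cite{Roy}, who reached $s>2/5$ on $\T^2$ with the almost conserved energies of \cite{CKSTT}. Arguments of this kind add up estimates over many short time intervals, and they lose a power of the frequency in doing so.

Dodson \cite{Do} avoided this loss for radial solutions of the cubic wave equation in $\R^3$, by an induction on frequency based on local energy decay. Su and Zhao \cite{SZ} have recently carried out an induction on frequency for the cubic Schr\"odinger equation in $\R^3$ without symmetry. In both works the critical exponent is the one given by scaling. In our problem the critical waves are the thin caps produced by \eqref{boost}. To control them with the right power of the energy we need its quadratic and quartic parts at the same time.

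On the negative side, Lindblad and Sogge \cite{LS} proved ill-posedness below the Lorentz exponent for focusing equations, by transforming solutions that blow up. For the defocusing equation \eqref{nlw}, the results that we know of go back to Christ, Colliander and Tao \cite{CCT} and require $s<1/6$. The case $s=1/4$ of Theorem \ref{inflation} is a planar counterpart of Lindblad's endpoint counterexample \cite{Li} for quadratic equations in $\R^3$.

\vspace{0.3cm}
{\bf Notation:} The implicit constants in $\lesssim$, $\gtrsim$ and $\asymp$ may depend on $s$ only. We set $\hat f(\xi)=\int e^{-ix\cdot\xi}f(x)dx$ and $D=\sqrt{-\Delta}$. The \emph{spectrum} of a function is the support of its Fourier transform in $x$. Translations and convolutions act in $x$.

From now on $K,L,M,N\in\{1,2,4,\dots\}$. Fix a real radial $\chi\in C^\infty(\R^2)$, equal to $1$ for $|\xi|\leq1$ and to $0$ for $|\xi|\geq2$. Let $P_{\leq K}$ have symbol $\chi(\xi/K)$, and let $P_1=P_{\leq1}$ and $P_K=P_{\leq K}-P_{\leq K/2}$ for $K\geq2$. We write $u_K=P_Ku$ and $u_{\leq K}=P_{\leq K}u$, and we put $\Phi_K(x)=K^2(1+K|x|)^{-3}$. Unless another interval is named, time ranges over $[0,1]$. Then $L^qL^r$ stands for $L^q_tL^r_x$, and for a function of $(t,x)$ the norm $\norm{\cdot}_2$ is that of $L^2([0,1]\times\R^2)$.

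\section{The plan of the paper and the idea of the proof}

Section \ref{sec-local} recalls the local theory. In Section \ref{sec-prelim} we measure a function $a(t,x)$ by the best constant in the inequality $\norm{a\,e^{\pm itD}f}_2\leq C\norm{f}_{L^2}$, for $\hat f$ supported in a dyadic shell, and we show that this constant also controls the inhomogeneous equation.

The central estimate is proved in Section \ref{sec-flux}. It reads
\begin{equation}\label{flux-intro}
\norm{v\,e^{\pm itD}f}_2\lesssim\Bigl(\sup_H\int_H(\partial^\perp v)^2+v^4\Bigr)^{1/3}\norm{f}_{L^2},
\end{equation}
where $H$ ranges over null planes and $\partial^\perp$ is the spatial derivative tangent to $H$. No equation is imposed on $v$. If $v$ solves \eqref{nlw}, the supremum is bounded by a multiple of its energy, however large that is.

The proof of \eqref{flux-intro} has features in common with \cite[Sections 3 and 7]{Q}, although we use no theorem of that paper. There, polar coordinates reduce a bilinear estimate to the kernel $|\sin(\theta-\theta')|^{-1/2}$, and Lorentz transformations make caps of all widths equivalent. Here they lead to the kernel $(\mu+\mu^{-1}|\xi|^2\sin^2\theta)^{-1}$, which is adapted to caps of angular width $\mu/|\xi|$. Its integral is bounded independently of $\mu$, so we may select the width to suit $v$. The pairing of a superposition of plane waves with energy on null planes is due to Tataru \cite{Ta}, who introduced it for wave maps.

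In Section \ref{sec-using} we apply \eqref{flux-intro} to $u_{\leq N}$. If its energy and flux are much smaller than $N^{3/2}$, the nonlinearity is a small perturbation at frequency $N$ on the whole unit time interval. Initially the energy is $O(N^{2-2s})$, and $2-2s<3/2$ exactly when $s>1/4$. Section \ref{sec-global} closes the argument by a downward induction on $N$. The almost conservation of the truncated energy is in the spirit of \cite{CKSTT}, and the iteration over frequencies is that of Dodson \cite{Do}.

In the last section we prove Theorem \ref{inflation}. A thin cap at frequency $K$ sends the same amount of $\cH^{1/4}$ norm to each of the $\log K$ lower dyadic frequencies. Detecting such a transfer in the first nonlinear iterate is a method of Bejenaru and Tao \cite{BT}.

\section{The Strichartz inequalities and the local theory}\label{sec-local}

We use the following standard estimates.

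\begin{lemma}\label{strichartz}
Let $2\leq r\leq\infty$ and $2/q+1/r=1/2$. If $\Box u=F$ on $[0,T]$ with $T\leq1$, then on that interval
\begin{multline*}
K^{\frac{3}{2r}-\frac34}\norm{u_K}_{L^qL^r}+K^{-1}\norm{\partial_tu_K}_{L^\infty L^2}\\
\lesssim\norm{u_K(0)}_{L^2}+K^{-1}\norm{\partial_tu_K(0)}_{L^2}+K^{-1/4}\norm{F_K}_{L^{4/3}L^1}.
\end{multline*}
\end{lemma}

For $K\geq2$ this is \cite[Theorem 1.2]{KT}, applied with decay rate $1/2$ to $e^{\pm itD}$ at unit frequency and then rescaled. For $K=1$ it follows from Bernstein's inequality.

For $s>1/4$ and a time interval $I$ we define
\begin{equation}\label{Z}
\norm{u}_{Z^s(I)}^2=\sum_KK^{2s-1/2}\norm{u_K}_{L^{12}(I;L^3)}^2.
\end{equation}

\begin{prop}\label{local}
Let $s>1/4$. There exists $c>0$ with the following property. If $\norm{u[0]}_{\cH^s}<R$ and $T=c(1+R)^{-4}$, then \eqref{nlw} has a unique solution in $Z^s([0,T])$. It satisfies $u[\cdot]\in C([0,T];\cH^s)$ and depends analytically on the data in both spaces.
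\end{prop}

\begin{proof}
Write $Z=Z^s([0,T])$, and note that $\sum_L\norm{u_L}_{L^{12}L^3}\lesssim\norm{u}_Z$. A product of three dyadic pieces contributes at frequency $K$ only if one of them has index $L\geq K/8$. By H\"older's inequality,
\[\norm{P_K(u^{(1)}u^{(2)}u^{(3)})}_{L^{4/3}L^1}\lesssim T^{1/2}\sum_{j=1}^3\sum_{L\geq K/8}\norm{u^{(j)}_L}_{L^{12}L^3}\prod_{i\neq j}\norm{u^{(i)}}_Z.\]
We multiply by $K^{s-1/4}$ and take the $\ell^2$ norm in $K$. Since $s>1/4$, Young's inequality bounds the result by $CT^{1/2}\prod_j\norm{u^{(j)}}_Z$. By Lemma \ref{strichartz} with $r=3$ and $r=2$, the Duhamel term is thus a trilinear map from $Z^3$ to $Z\cap C([0,T];\cH^s)$ of norm $O(T^{1/2})$. The contraction principle gives existence and analyticity. Uniqueness in all of $Z$ follows from the same estimate on shorter intervals.
\end{proof}

Regular solutions belong to $Z^s(I)$, so they agree with the solutions just constructed.

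\section{Preliminaries for the flux bound}\label{sec-prelim}

\begin{define}
Let $K\geq2$ and $\Sigma_K=\{K/2\leq|\xi|\leq2K\}$. For functions $a,w$ on $[0,1]\times\R^2$ we set
\begin{align*}
\norm{a}_{W_K}&=\sup\{\norm{a\,e^{\pm itD}f}_2:\ \norm{f}_{L^2}\leq1,\ \operatorname{supp}\hat f\subset\Sigma_K\},\\
\norm{w}_{X_K}&=\sup\{\norm{aw}_2:\ \norm{a}_{W_K}\leq1\},
\end{align*}
where the first supremum includes both signs.
\end{define}

Both norms are translation invariant, and both are monotone in the absolute value of the function. By definition
\begin{equation}\label{WX}
\norm{aw}_2\leq\norm{a}_{W_K}\norm{w}_{X_K},
\end{equation}
and $\norm{e^{\pm itD}f}_{X_K}\leq\norm{f}_{L^2}$ if $\hat f$ is supported in $\Sigma_K$. We also have
\begin{equation}\label{basic}
\begin{gathered}
\norm{a}_{W_K}\leq\norm{a}_{L^2L^\infty},\qquad
\norm{a}_{W_K}\lesssim K^{3/4}\norm{a}_{L^\infty L^2},\\
\norm{w}_{L^\infty L^2}\leq\norm{w}_{X_K}.
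\end{gathered}
\end{equation}
The first bound holds because $e^{\pm itD}$ is unitary, and the second comes from Lemma \ref{strichartz} with $r=\infty$. The third follows from the first by taking $a$ to depend on $t$ alone.

The next lemma uses the dyadic splitting of Rademacher and Menshov.

\begin{lemma}\label{duhamel}
Let $K\geq2$. Suppose that $\Box w=F\in L^1L^2$, that $w[0]=0$, and that $|F|\leq|bg|$ for some functions $b$ and $g$. Then
\[\norm{w_K}_{X_K}+K^{-1}\norm{\partial_tw_K}_{X_K}\lesssim\frac{\log K}{K}\,\norm{b}_{W_K}\norm{g}_2.\]
\end{lemma}

\begin{proof}
We may assume that $F=bg$ and $\norm{b}_{W_K}=1$. By Duhamel's formula it suffices to show that, when $\norm{a}_{W_K}\leq1$, the operator
\[g\mapsto a(t)\int_0^te^{\pm i(t-t')D}m(D/K)\,b(t')g(t')\,dt'\]
has norm $O(\log K)$ on $L^2([0,1]\times\R^2)$. Here $m$ is a fixed smooth function supported in $[1/2,2]$.

Let $2^n=4K$. Up to a null set, the triangle $0\leq t'\leq t\leq1$ is the disjoint union of the following sets:
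\begin{itemize}
\item[(i)] the squares $\{t'\in J^-,\ t\in J^+\}$, where $J^-$ and $J^+$ are the left and right halves of a dyadic interval $J$ of length $2^{-j}$, $0\leq j<n$;
\item[(ii)] the triangles $\{t',t\in J,\ t'\leq t\}$, where $J$ is dyadic of length $2^{-n}$.
\end{itemize}
On a square, the operator is a composition of $f\mapsto ae^{\pm itD}f$, the multiplier $m(D/K)$, and the adjoint of $f\mapsto\bar be^{\pm it'D}f$. Its norm is therefore $O(1)$. For fixed $j$ the intervals $J$ are disjoint, so the squares of that size together have norm $O(1)$. All the squares contribute $O(n)$.

Now let $|J|=1/(4K)$, $t_0\in J$ and $x_0\in\R^2$. If $\hat f$ is the indicator function of $\Sigma_K$, then
\[|e^{i(t-t_0)D}f(x-x_0)|\gtrsim K\norm{f}_{L^2}\quad\text{for }t\in J,\ |x-x_0|\leq1/(4K).\]
Testing $a$ and $b$ on these waves and summing over a covering by balls, we get
\[\sup_y\int_J\int_{\R^2}\Phi_K(x-y)\bigl(|a(t,x)|^2+|b(t,x)|^2\bigr)dx\,dt\lesssim1.\]
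For $t,t'\in J$ the kernel of $e^{\pm i(t-t')D}m(D/K)$ is $O(\Phi_K)$. With all integrals over $(J\times\R^2)^2$, the Cauchy--Schwarz inequality gives, for any $G$,
\begin{align*}
\int&|Ga|(t,x)\,\Phi_K(x-y)\,|bg|(t',y)\\
&\leq\Bigl(\int|G(t,x)|^2\Phi_K(x-y)|b(t',y)|^2\Bigr)^{\frac12}\Bigl(\int|a(t,x)|^2\Phi_K(x-y)|g(t',y)|^2\Bigr)^{\frac12}\\
&\lesssim\norm{G}_{L^2(J\times\R^2)}\norm{g}_{L^2(J\times\R^2)}.
\end{align*}
Hence the triangles together contribute $O(1)$.
\end{proof}

\section{The flux bound for free waves}\label{sec-flux}

For $\om\in S^1$ let $\om^\perp$ be its rotation by $\pi/2$, and write $\partial_\om=\om\cdot\nabla$ and $\partial_\om^\perp=\om^\perp\cdot\nabla$. We integrate over the null plane $H(\om,c)=\{x\cdot\om-t=c\}$ according to
\[\int_{H(\om,c)}G=\int_0^1\int_\R G\bigl(t,(t+c)\om+y\om^\perp\bigr)\,dy\,dt.\]
A further integration in $c\in\R$ gives the integral of $G$ over $[0,1]\times\R^2$. Translating $G$ only shifts the parameter $c$.

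\begin{lemma}\label{angular}
Let $K\geq2$ and $\mu>0$, and let $a\in L^2([0,1]\times\R^2)$ be real and smooth, with $a$ and $\nabla a$ bounded. Then $\norm{a}_{W_K}\lesssim\cN(a)$, where
\[\cN(a)^2=\sup_{\om,c}\int_{H(\om,c)}\mu|a|^2+\mu^{-1}|\partial_\om^\perp a|^2.\]
The constant is independent of $K$ and $\mu$.
\end{lemma}

\begin{proof}
Let $\phi=e^{\pm itD}f$ with $\hat f$ supported in $\Sigma_K$. By density we may assume that $\hat f$ is bounded. Splitting $f$ into four pieces, we may also assume that there is a unit vector $\nu$ such that $K/4\leq\xi\cdot\nu\leq2K$ on the support of $\hat f$.

We first remove the low frequencies from the product. Let $m-\frac12$ be a real odd function in $C_c^\infty(\R)$ that equals $\frac12$ on $[\frac18,3]$, and let $a_+$ be obtained from $a$ by the multiplier $m(\xi\cdot\nu/K)$. This multiplier is a convolution with a measure of total variation $O(1)$, so $\cN(a_+)\lesssim\cN(a)$ by Minkowski's inequality. Since $a$ is real and $m(y)+m(-y)=1$, we have $a=a_++\overline{a_+}$. Therefore
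\[|a\phi|\leq2|h|,\qquad h:=a_+\phi.\]
As $m$ vanishes on $[-3,-\frac18]$, the spectrum of $h$ lies in $\{|\xi|\geq K/8\}$.

In polar coordinates $\phi(t,x)=\int_{S^1}g(\om,x\cdot\om-t)\,d\om$, where
\[g(\om,c)=\frac1{(2\pi)^2}\int_0^\infty e^{\mp i\rho c}\hat f(\mp\rho\om)\,\rho\,d\rho.\]
By Plancherel's theorem in $c$, we have $\norm{g}_{L^2(S^1\times\R)}\lesssim K^{1/2}\norm{f}_{L^2}$. Moreover
\[\norm{h}_2^2=\int_{S^1}\int_\R g(\om,c)\Bigl(\int_{H(\om,c)}a_+\bar h\Bigr)dc\,d\om.\]

Let $\Lambda_\om$ be the multiplier with symbol $(\mu+\mu^{-1}(\xi\cdot\om^\perp)^2)^{1/2}$. It acts separately on each line parallel to $\om^\perp$, and so
\[\Bigl|\int_{H(\om,c)}a_+\bar h\Bigr|=\Bigl|\int_{H(\om,c)}\Lambda_\om a_+\,\overline{\Lambda_\om^{-1}h}\Bigr|\leq\cN(a_+)\Bigl(\int_{H(\om,c)}|\Lambda_\om^{-1}h|^2\Bigr)^{1/2}.\]
The Cauchy--Schwarz inequality in $(\om,c)$ now gives
\begin{equation}\label{before-angle}
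\norm{h}_2^2\lesssim\cN(a)\,K^{1/2}\norm{f}_{L^2}\Bigl(\int_{S^1}\norm{\Lambda_\om^{-1}h}_2^2\,d\om\Bigr)^{1/2}.
\end{equation}
On the spectrum of $h$,
\[\int_0^{2\pi}\frac{d\theta}{\mu+\mu^{-1}|\xi|^2\sin^2\theta}=\frac{2\pi}{(\mu^2+|\xi|^2)^{1/2}}\leq\frac{16\pi}{K}.\]
By Plancherel's theorem the last factor in \eqref{before-angle} is $O(K^{-1/2}\norm{h}_2)$. Since $\norm{h}_2$ is finite, we conclude that $\norm{h}_2\lesssim\cN(a)\norm{f}_{L^2}$.
\end{proof}

In the rest of this section $v$ is a real function in $\bigcap_mC^\infty([0,1];H^m)$. We define
\[\cF(v)=\sup_{\om,c}\int_{H(\om,c)}(\partial_\om^\perp v)^2+v^4.\]

\begin{prop}[Flux bound]\label{flux}
For all $K\geq2$ we have $\norm{v}_{W_K}\lesssim\cF(v)^{1/3}$.
\end{prop}

\begin{proof}
Fix a real $\zeta\in C^\infty(\R)$ with $\zeta(y)=0$ for $|y|\leq1$ and $\zeta(y)=y$ for $|y|\geq2$. For $\mu>0$ let $a=\mu\zeta(v/\mu)$. Then
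\[|v-a|\lesssim\mu,\qquad a^2\lesssim\mu^{-2}v^4,\qquad|\partial_\om^\perp a|\lesssim|\partial_\om^\perp v|.\]
We use \eqref{basic} for $v-a$ and Lemma \ref{angular} for $a$, and obtain
\[\norm{v}_{W_K}^2\lesssim\mu^2+\mu^{-1}\cF(v).\]
It remains to take $\mu=\cF(v)^{1/3}$.
\end{proof}

The density of the energy flux through $H(\om,c)$ is
\[e_\om(v)=e(v)+\partial_tv\,\partial_\om v=\tfrac12(\partial_tv+\partial_\om v)^2+\tfrac12(\partial_\om^\perp v)^2+\tfrac14v^4.\]
We collect energy and flux in the quantity
\[\cE(v)=\sup_{0\leq t\leq1}\int_{\R^2}e(v)\,dx+\sup_{\om,c}\int_{H(\om,c)}e_\om(v).\]
It is finite by the trace theorem.

\begin{cor}\label{flux-dt}
If $v$ has spectrum in $\{|\xi|\leq2N\}$ and $\cE(v)\leq N^2$, then $\norm{\partial_tv}_{W_K}\lesssim N\cE(v)^{1/3}$ for all $K\geq2$.
\end{cor}

\begin{proof}
It suffices to prove that $\cF(N^{-1}\partial_tv)\lesssim\cE(v)$. Fix $\om$ and write $\partial_tv=z-\partial_\om v$. On functions with the given spectrum, $N^{-1}\partial_\om$ and $N^{-1}\partial_\om^\perp$ are convolutions with kernels of $L^1$ norm $O(1)$. Minkowski's inequality therefore takes care of $N^{-1}\partial_\om v$, and it also gives
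\[\int_{H(\om,c)}(N^{-1}\partial_\om^\perp z)^2\lesssim\sup_{c'}\int_{H(\om,c')}z^2\lesssim\cE(v).\]
By Bernstein's inequality $\norm{z}_{L^\infty}\lesssim N\cE(v)^{1/2}$. Hence
\[\int_{H(\om,c)}(N^{-1}z)^4\lesssim N^{-2}\cE(v)^2\leq\cE(v).\qedhere\]
\end{proof}

\section{Using the flux bound}\label{sec-using}

In this section and the next, $1/4<s<1$ and $u$ is a regular solution of \eqref{nlw}. We set
\[\cE_N=\cE(u_{\leq N}),\qquad\kappa_N=N^{-3/2}\cE_N,\]
and, for $K\geq2$,
\begin{gather*}
x_K=\norm{u_K}_{X_K}+K^{-1}\norm{\partial_tu_K}_{X_K},\qquad S(K)=\sup_{L\geq K}L^sx_L,\\
d_K=\norm{u_K(0)}_{L^2}+K^{-1}\norm{\partial_tu_K(0)}_{L^2}.
\end{gather*}
Lemma \ref{duhamel} with $b=1$ and $g=u^3$ shows that $S(K)$ is finite. For $L<M$ we have $u_{\leq L}=P_{\leq L}u_{\leq M}$, so Minkowski's inequality gives
\begin{equation}\label{monotone}
\cE_L\lesssim\cE_M\lesssim\cE(u)\quad\text{for }L\leq M.
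\end{equation}

We decompose the nonlinearity by telescoping. For $L\geq32$,
\[u_{\leq L}^3-u_{\leq L/2}^3=u_LQ_L,\qquad Q_L=u_{\leq L}^2+u_{\leq L}u_{\leq L/2}+u_{\leq L/2}^2.\]
Let $Q_L'=Q_L-3u_{\leq L/16}^2$, and let
\[b_L=|u_{\leq L}|+|u_{\leq L/2}|+|u_{\leq L/16}|,\qquad\tilde u_L=\sum_{L/8\leq L'\leq L}|u_{L'}|.\]
Then
\begin{equation}\label{pointwise}
|Q_L|\leq b_L^2,\qquad|Q_L'|\lesssim b_L\tilde u_L,
\end{equation}
and
\begin{equation}\label{spectrum}
u_Lu_{\leq L/16}^2\ \text{ has spectrum in }\{|\xi|\geq L/4\}.
\end{equation}
By Proposition \ref{flux} and \eqref{monotone},
\begin{equation}\label{b-bound}
\norm{b_L}_{W_K}\lesssim\cE_L^{1/3}=L^{1/2}\kappa_L^{1/3}\quad\text{for every }K\geq2.
\end{equation}

We first bound the high frequencies of $u$ in terms of the numbers $\kappa_L$.

\begin{prop}\label{high}
Let $K\geq2$ and $M\geq\max(16,K/16)$, and suppose that $\kappa_L\leq1$ for all $L>M$. Then
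\[x_K\lesssim d_K+\frac{\log K}{K}\,\cE_M+\log K\sum_{L>M}\Bigl(\frac LK\Bigr)^{1/4}\kappa_L^{2/3}x_L.\]
If $M=K/16$, the middle term may be omitted.
\end{prop}

\begin{proof}
The free evolution of the data contributes $O(d_K)$. We apply Lemma \ref{duhamel} to each term of
\[u^3=u_{\leq M}^3+\sum_{L>M}u_LQ_L.\]
The series converges in $L^2$ because $u$ is regular.

For the first term we take $b=1$ and use the Gagliardo--Nirenberg inequality $\norm{f}_{L^6}^3\lesssim\norm{f}_{L^4}^2\norm{\nabla f}_{L^2}$, which gives $\norm{u_{\leq M}^3}_2\lesssim\cE_M$. If $M=K/16$, this term has spectrum in $\{|\xi|\leq3K/8\}$ and is annihilated by $P_K$.

Let $M<L\leq16K$, so that $L\asymp K$. We take $b=b_L$ and $g=b_Lu_L$. By \eqref{WX} and \eqref{b-bound},
\[\norm{b}_{W_K}\norm{g}_2\lesssim L\kappa_L^{2/3}x_L\lesssim K(L/K)^{1/4}\kappa_L^{2/3}x_L.\]

Let $L\geq32K$. By \eqref{spectrum} we may replace $Q_L$ by $Q_L'$, and by \eqref{pointwise} we may take $b=C\tilde u_L$ and $g=b_Lu_L$. From \eqref{basic} and \eqref{monotone},
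\[\norm{\tilde u_L}_{W_K}\lesssim K^{3/4}L^{-1}\cE_L^{1/2}=K^{3/4}L^{-1/4}\kappa_L^{1/2}.\]
Thus $\norm{b}_{W_K}\norm{g}_2\lesssim K(L/K)^{1/4}\kappa_L^{5/6}x_L$, which suffices since $\kappa_L\leq1$.
\end{proof}

In the other direction, the high frequencies control the energy and the flux of $u_{\leq N}$.

\begin{prop}\label{energy}
Let $N\geq128$, and suppose that $\kappa_L\leq1$ for all $L\geq N/4$. Then
\[\cE_N\lesssim\int_{\R^2}e(u_{\leq N})(0,x)\,dx+N^{2-2s}S(N/32)^2.\]
\end{prop}

\begin{proof}
Write $v=u_{\leq N}$ and $S=S(N/32)$, and let $B$ denote the right hand side. We have
\begin{equation}\label{divergence}
\partial_te(v)-\operatorname{div}(\partial_tv\nabla v)=\partial_tv\,R,\qquad R=v^3-P_{\leq N}(u^3).
\end{equation}
Since $P_{\leq N}$ fixes $u_{\leq N/8}^3$,
\[R=\sum_{L\geq N/4}\Pi_L(u_LQ_L),\]
where $\Pi_L=1-P_{\leq N}$ for $L\leq N$ and $\Pi_L=-P_{\leq N}$ for $L>N$. Each $\Pi_L$ is a convolution with a measure of total variation $O(1)$.

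Fix $\psi\in C^\infty(\R)$ increasing from $0$ to $1$, with spectrum in $[-\frac1{64},\frac1{64}]$ and with $\psi'\gtrsim1$ on $[-1,1]$. For instance, $\psi'$ can be a multiple of the squared modulus of a function whose Fourier transform is a nonnegative bump on $[-\frac1{128},\frac1{128}]$. Let $h$ be either the constant $1$ or the function $\psi(N(x\cdot\om-t-c))$. In both cases $0\leq h\leq1$, and $h$ has spectrum in $\{|\xi|\leq N/64\}$. We claim that
\begin{equation}\label{error}
\int_0^1\Bigl|\int_{\R^2}h\,\partial_tv\,R\,dx\Bigr|\,dt\lesssim N^{2-2s}S^2.
\end{equation}

By \eqref{WX} and \eqref{b-bound}, $\norm{b_Lu_L}_2\lesssim L^{1/2-s}S$. We split $Q_L=Q_L'+3u_{\leq L/16}^2$. By \eqref{pointwise} and Corollary \ref{flux-dt}, the term with $Q_L'$ contributes to \eqref{error} at most a constant times
\[\sup_y\norm{\partial_tv(\cdot,\cdot+y)\,\tilde u_L}_2\,\norm{b_Lu_L}_2\lesssim N^{3/2}L^{1/2-2s}S^2.\]
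Because $s>1/4$, the sum over $L\geq N/4$ is $O(N^{2-2s}S^2)$.

By \eqref{spectrum}, the term with $u_{\leq L/16}^2$ contributes nothing when $L\geq16N$. When $N/4\leq L\leq8N$, its spectrum lies in $\{|\xi|\geq N/16\}$, so it is orthogonal to $h\,\partial_tu_{\leq N/64}$. We may then replace $\partial_tv$ by the sum of $\partial_tu_M$ over $N/32\leq M\leq N$. Each of the $O(1)$ pairs $(L,M)$ contributes at most a constant times
\[\sup_y\norm{\partial_tu_M(\cdot,\cdot+y)\,b_L}_2\,\norm{b_Lu_L}_2\lesssim M^{1-s}L^{1-s}S^2\lesssim N^{2-2s}S^2.\]
This proves \eqref{error}.

We multiply \eqref{divergence} by $h$ and integrate. The choice $h=1$ gives $\sup_t\int e(v)\,dx\lesssim B$. For the other choice,
\[\frac{d}{dt}\int h\,e(v)\,dx=-\int N\psi'\bigl(N(x\cdot\om-t-c)\bigr)e_\om(v)\,dx+\int h\,\partial_tv\,R\,dx.\]
Since $e(v)$ and $e_\om(v)$ are nonnegative, we get for all $\om$ and $c$
\[N\int_{c-1/N}^{c+1/N}\Bigl(\int_{H(\om,c')}e_\om(v)\Bigr)dc'\lesssim B.\]
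Finally, $v=P_{\leq2N}v$, so Jensen's inequality gives $e_\om(v)\lesssim\Phi_N*e_\om(v)$. Therefore
\[\int_{H(\om,c)}e_\om(v)\lesssim\int_\R\frac{N}{(1+N|c-c'|)^2}\Bigl(\int_{H(\om,c')}e_\om(v)\Bigr)dc'\lesssim B.\qedhere\]
\end{proof}

\section{The proof of global well-posedness}\label{sec-global}

We now combine Propositions \ref{high} and \ref{energy} into an a priori bound.

\begin{prop}\label{apriori}
There exists $C=C(s)<\infty$ such that every regular solution of \eqref{nlw} satisfies
\[\sup_{0\leq t\leq1}\norm{u[t]}_{\cH^s}\leq A^C,\qquad A:=2+\norm{u[0]}_{\cH^s}.\]
\end{prop}

\begin{proof}
Let $\beta=s-\frac14\in(0,\frac34)$. Let $N_0$ be the least dyadic number not smaller than $A^{C_0}$, where $C_0=C_0(s)$ is large. Below, every requirement that $N$ be large is met by increasing $C_0$. We claim that
\begin{equation}\label{claim}
\kappa_N\leq N^{-\beta}\quad\text{for all }N\geq N_0.
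\end{equation}
By \eqref{monotone}, $\kappa_N\lesssim N^{-3/2}\cE(u)$, so the inequality holds beyond some value of $N$ that depends on $u$. We may therefore argue by downward induction. Fix $N\geq N_0$, and assume that $\kappa_L\leq L^{-\beta}$ for all $L\geq2N$.

Let $K_0$ be the least dyadic number not smaller than $N^{1-\beta/3}$, so that $K_0\geq N^{3/4}$. For $K_0\leq L\leq N$, \eqref{monotone} gives
\[\kappa_L\lesssim L^{-3/2}\cE_{2N}\lesssim N^{-\beta/2}.\]
Hence $\kappa_L\lesssim L^{-\beta/2}$ for all $L\geq K_0$, and in particular $\kappa_L\leq1$ for these $L$.

For $K\geq8K_0$ we apply Proposition \ref{high} with $M=K/16$:
\begin{equation}\label{one-step}
\begin{split}
K^sx_K&\lesssim K^sd_K+\log K\sum_{L\geq K/8}\Bigl(\frac KL\Bigr)^\beta L^{-\beta/3}S(K/8)\\
&\lesssim K^sd_K+K^{-\beta/4}S(K/8).
\end{split}
\end{equation}
We have $K^sd_K\lesssim A$ and $K^{-\beta/4}\leq N^{-3\beta/16}$. Since $N$ is large and $S$ is nonincreasing, there is $C_1=C_1(s)$ such that
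\begin{equation}\label{recursion}
S(K)\leq C_1A+N^{-\beta/6}S(K/8)\quad\text{for all }K\geq8K_0.
\end{equation}

To start this recursion we need a crude bound. For $K_0\leq K\leq4K_0$ we apply Proposition \ref{high} with $M=N$, and find in the same way that
\[K^sx_K\leq C(A+N^{3/2})+N^{-\beta/6}S(K_0).\]
Together with \eqref{recursion} for $K=8K_0$, this gives $S(K_0)\leq CN^2+\frac12S(K_0)$. As $S(K_0)$ is finite, $S(K_0)\lesssim N^2$.

Let $j=\lceil12/\beta\rceil$. For large $N$ we have $8^jK_0\leq N/32$, and $j$ iterations of \eqref{recursion} yield
\begin{equation}\label{S-bound}
S(N/32)\leq S(8^jK_0)\leq2C_1A+N^{-2}S(K_0)\lesssim A.
\end{equation}
By the embedding $H^{1/2}\subset L^4$, the initial energy of $u_{\leq N}$ is $O(A^4N^{2-2s})$. Proposition \ref{energy} now gives
\[\cE_N\lesssim A^4N^{2-2s}=A^4N^{3/2-2\beta}.\]
Thus $\kappa_N\leq N^{-\beta}$ if $C_0$ is large, which proves \eqref{claim}.

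In particular \eqref{one-step} and \eqref{S-bound} hold with $N=N_0$. They give
\[K^sx_K\lesssim K^sd_K+AK^{-\beta/4}\quad\text{for }K>N_0.\]
We sum the squares and use the last bound in \eqref{basic}, obtaining
\[\norm{(1-P_{\leq N_0})u[t]}_{\cH^s}\lesssim A\quad\text{for }0\leq t\leq1.\]
On the other hand, $\cE_{N_0}\leq N_0^2$ bounds the first derivatives of $u_{\leq N_0}$ in $L^\infty L^2$ by $CN_0$. After an integration in time, $\norm{P_{\leq N_0}u[t]}_{\cH^1}\lesssim A+N_0$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $\la\geq1$, the dilation $u\mapsto\la u(\la t,\la x)$ and its inverse change $\cH^s$ norms by at most a fixed power of $\la$. Proposition \ref{apriori} and time reversal therefore give \eqref{growth} for regular solutions.

Fix $T$ and an open ball in $\cH^s$. By \eqref{growth} there is $R$ such that all regular solutions with data in the ball have $\cH^s$ norm at most $R/2$ on $[-T,T]$. Proposition \ref{local} solves the equation for all data in the ball up to time $c(1+R)^{-4}$. By density and continuous dependence, these solutions also satisfy \eqref{growth} and the bound $R/2$. The step can thus be repeated with the same length, in both time directions, until $[-T,T]$ is covered. Uniqueness and analyticity are inherited from the finitely many steps.
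\end{proof}

\begin{proof}[Proof of Corollary \ref{torus}]
Let $\rho\in C_c^\infty(\R^2)$ have lattice translates that add up to $1$. Let $\tilde\rho\in C_c^\infty(\R^2)$ equal $1$ within distance $T+1$ of the support of $\rho$. Given periodic data, we multiply them by $\tilde\rho$, solve \eqref{nlw} in $\R^2$, multiply the solution by $\rho$, and periodize. The linear operations are bounded in the $\cH^s$ norms, so the resulting map is analytic by Theorem \ref{main}. For smooth data it returns the periodic solution, by finite speed of propagation.
\end{proof}

\section{On norm inflation}

We turn to Theorem \ref{inflation}. We start from a free wave whose frequencies lie in a pair of opposite caps of the shape produced by \eqref{boost}.

Fix an even $\varphi\in C^\infty(\R^2)$ with $0\leq\varphi\leq1$ that is supported in $\{1\leq|\xi_1|\leq10,\ |\xi_2|\leq\frac12\}$ and equals $1$ on $\{2\leq|\xi_1|\leq9,\ |\xi_2|\leq\frac14\}$. For large $K$ we set
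\begin{gather*}
g(\xi)=K^{-1}\varphi(\xi_1/K,\xi_2/K^{1/2}),\qquad\tau(\xi)=\sgn(\xi_1)|\xi|,\\
\phi(t,x)=\int_{\R^2}e^{i(x\cdot\xi-t\tau(\xi))}g(\xi)\,d\xi.
\end{gather*}
Then $\phi$ is real, $\Box\phi=0$, $|\phi|\lesssim K^{1/2}$, and $\norm{\phi[0]}_{\cH^s}\asymp K^{s-1/4}$ for every $s$. By Lemma \ref{strichartz} with $r=3$, we have $\norm{\phi}_{L^4L^3}\lesssim1$. Let
\[\ell=\log K,\qquad\eps=\ell^{-1/5},\]
and let $u$ be the regular solution with $u[0]=\eps\phi[0]$. Its energy is $O(K^{3/2})$.

\begin{lemma}\label{perturbation}
If $K$ is large, then $\norm{u^3-\eps^3\phi^3}_{L^1L^1}\lesssim\ell^{-1/15}\eps^3$.
\end{lemma}

\begin{proof}
We work on $[0,T]$ with $T\leq1$. Let $w=u-\eps\phi$ and $Y=Y(T)=\norm{u}_{L^4L^3}$, so that $\norm{\Box w}_{L^{4/3}L^1}=Y^3$. Lemma \ref{strichartz} with $r=2$ and $r=4$ gives
\[\norm{w_M}_{L^4L^2}\lesssim M^{-1/4}Y^3,\qquad\norm{w_M}_{L^4L^4}\lesssim M^{1/8}Y^3.\]
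We expand the cube of $w_{\leq K^4}$ and apply H\"older's inequality, with the highest frequency in $L^4L^2$:
\[\norm{w_{\leq K^4}}_{L^4L^3}^3\lesssim Y^9\sum_{M_1\leq M_2\leq M_3\leq K^4}(M_1M_2)^{1/8}M_3^{-1/4}\lesssim\ell\,Y^9.\]
Conservation of energy gives $\norm{\nabla w}_{L^\infty L^2}\lesssim K^{3/4}$. By Bernstein's inequality,
\[\norm{w-w_{\leq K^4}}_{L^\infty L^3}\lesssim K^{-8/3}K^{3/4}\leq K^{-1}.\]
Hence
\begin{equation}\label{w-bound}
\norm{w}_{L^4L^3}\lesssim\ell^{1/3}Y^3+K^{-1},
\end{equation}
and so $Y\lesssim\eps+\ell^{1/3}Y^3$. The function $Y(T)$ is continuous and vanishes at $0$, and $\ell^{1/3}\eps^2=\ell^{-1/15}$ is small. It follows that $Y(1)\lesssim\eps$. Then \eqref{w-bound} gives $\norm{w}_{L^4L^3}\lesssim\ell^{-1/15}\eps$ on $[0,1]$, and H\"older's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{ratio}
Let $s\leq1/4$ and $t_0\in(0,1]$. If $K$ is large in terms of $t_0$, then
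\[\norm{u[t_0]}_{\cH^s}\gtrsim t_0\,\ell^{1/10}\norm{u[0]}_{\cH^s}.\]
\end{lemma}

\begin{proof}
Let $\eta$ belong to $\Omega=\{1\leq\eta_1<K,\ |\eta_2|\leq\eta_1^{1/2}/12\}$. With $\xi''=\eta-\xi-\xi'$,
\[e^{it|\eta|}\widehat{\phi^3}(t,\eta)=(2\pi)^2\iint e^{it(|\eta|-\tau(\xi)-\tau(\xi')-\tau(\xi''))}g(\xi)g(\xi')g(\xi'')\,d\xi\,d\xi'.\]
We have $|\tau(\xi)-\xi_1|\leq\frac18$ on the support of $g$, and $0\leq|\eta|-\eta_1\leq\frac18$. The phase therefore has absolute value at most $\frac12$ for $0\leq t\leq1$. If $\xi$ and $\xi'$ lie in $[3K,4K]\times[-K^{1/2}/12,K^{1/2}/12]$, all three factors $g$ equal $K^{-1}$. As $g\geq0$, the real part of the integral is bounded below by a positive constant.

The function $z=\partial_t\hat u-i|\eta|\hat u$ satisfies
\[\partial_t(e^{it|\eta|}z)=-e^{it|\eta|}\widehat{u^3},\]
and $z(0,\eta)=0$ on $\Omega$. We integrate over $[0,t_0]$ and apply Lemma \ref{perturbation}. For large $K$ this gives $|z(t_0,\eta)|\gtrsim t_0\eps^3$ on $\Omega$. Consequently
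\[\norm{u[t_0]}_{\cH^s}^2\gtrsim t_0^2\eps^6\int_\Omega|\eta|^{2s-2}d\eta\gtrsim t_0^2\eps^6\int_1^K\eta_1^{2s-1/2}\frac{d\eta_1}{\eta_1}\geq t_0^2\eps^6K^{2s-1/2}\ell,\]
where the last step uses $s\leq1/4$. Since $\norm{u[0]}_{\cH^s}\asymp\eps K^{s-1/4}$ and $\eps^2\ell^{1/2}=\ell^{1/10}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inflation}]
Taking $K$ large in Lemma \ref{ratio}, we find a regular solution with
\[0<\norm{u[0]}_{\cH^s}<\delta/4\quad\text{and}\quad\norm{u[t_0]}_{\cH^s}>8\delta^{-2}\norm{u[0]}_{\cH^s}.\]
The flow is continuous in $\cH^{1/2}$ by Theorem \ref{main}. We may therefore assume that $u[0]$ is smooth and compactly supported.

Choose an integer $n$ with $\delta/4\leq n^{1/2}\norm{u[0]}_{\cH^s}\leq\delta/2$, and let
\[U(t,x)=\sum_{j=1}^nu(t,x_1-jR,x_2).\]
For large $R$ the summands have disjoint supports when $0\leq t\leq1$, so $U$ solves \eqref{nlw} on that interval. By the Riemann--Lebesgue lemma, $\norm{U[t]}_{\cH^s}\to n^{1/2}\norm{u[t]}_{\cH^s}$ as $R\to\infty$. The limit is at most $\delta/2$ for $t=0$ and at least $2/\delta$ for $t=t_0$. For large $R$, the solution with data $U[0]$ has the required properties.
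\end{proof}

\end{document}
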